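\documentclass[a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}

\title{A bandwidth theorem for graphs of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bandwidth Theorem of B\"ottcher, Schacht and Taraz embeds spanning graphs whose maximum degree is bounded by a constant. We remove this restriction. For all $k$ and $\gamma>0$ there is $C$ such that every $n$-vertex graph with minimum degree at least $\big(\frac{k-1}{k}+\gamma\big)n$ contains every $k$-colourable $n$-vertex graph with degeneracy $D$, maximum degree $\Delta\ge2$ and bandwidth at most $n/(C^D\log^2\Delta)$. Both $D$ and $\Delta$ may grow with $n$.

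In particular, after enlarging $C$, bandwidth $C^{-\Delta}n$ always suffices. This replaces a tower-type bound and is best possible up to the value of $C$. For graphs of bounded degeneracy, bandwidth $o(n/\log^2n)$ suffices with no assumption on the maximum degree, which is best possible up to one logarithmic factor.
\end{abstract}
\maketitle

\section{Introduction}

Dirac's theorem says that minimum degree $n/2$ forces a Hamilton cycle in an $n$-vertex graph. Much of extremal graph theory asks for the corresponding condition for other spanning subgraphs $H$, and a very general answer can be given in terms of chromatic number and bandwidth. A graph has \emph{bandwidth} at most $b$ if its vertices can be numbered $1,\dots,n$ so that the numbers of adjacent vertices differ by at most $b$. The following theorem was conjectured by Bollob\'as and Koml\'os.

\begin{theorem}[Bandwidth Theorem~\cite{BST}]\label{thm:BST}
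Given $k$, $\Delta$ and $\gamma>0$, there is $\beta>0$ such that, for large $n$, every $n$-vertex graph with minimum degree at least $\big(\frac{k-1}{k}+\gamma\big)n$ contains every $k$-colourable $n$-vertex graph with maximum degree at most $\Delta$ and bandwidth at most $\beta n$. \qed
\end{theorem}

Allen, B\"ottcher, Ehrenm\"uller and Taraz~\cite{ABET} carried this over to subgraphs of sparse random graphs, for graphs $H$ with many vertices outside triangles. With Schnitzer~\cite{ABEST} they then found a condition on the host graph that makes this extra assumption unnecessary; see~\cite{ABKN} for a recent related result. In all of these theorems $\Delta$ is a constant. The reason lies in the method. The blow-up lemma~\cite{KSSblow} needs a regularity parameter that shrinks with $\Delta$, and so $1/\beta$ is a tower-type function of $\Delta$. This leaves two basic questions, even for dense hosts. How small must the bandwidth really be, in terms of $\Delta$? And must the degrees of $H$ be bounded at all, or is it enough that $H$ is sparse?

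There are partial answers. Conlon~\cite{Conlon} and Fox and Sudakov~\cite{FS} showed that dense graphs contain all bipartite graphs of maximum degree $\Delta$ on $2^{-O(\Delta)}n$ vertices. For recent progress on the associated Ramsey problem, see Dragani\'c and Sudakov~\cite{DS}. B\"ottcher, Taraz and W\"urfl~\cite{BTW} extended Theorem~\ref{thm:BST} to graphs of bounded arrangeability with $\Delta\le\sqrt n/\log n$. For the wider class of graphs of bounded degeneracy, Lee~\cite{LeeBW} proved an almost spanning version for sufficiently small bandwidth. Lang and Sanhueza-Matamala~\cite{LSM} found a spanning blow-up of a cycle, with parts of logarithmic size, in every graph of minimum degree $(\frac12+\gamma)n$.

Our main result addresses both questions. Recall that a graph is \emph{$D$-degenerate} if each of its subgraphs has a vertex of degree at most $D$.

\begin{theorem}[Main result]\label{thm:main}
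For each $k\ge2$ and $\gamma>0$ there is a constant $C$ such that the following holds for all integers $n\ge1$, $D\ge1$ and $\Delta\ge2$. Let $G$ be an $n$-vertex graph with $\delta(G)\ge\big(\frac{k-1}{k}+\gamma\big)n$. Let $H$ be a $k$-colourable, $D$-degenerate graph on $n$ vertices with $\Delta(H)\le\Delta$ and bandwidth at most
\[\frac{n}{C^D\log^2\Delta}\,.\]
Then $G$ contains a copy of $H$.
\end{theorem}

Taking $D=\Delta$, or taking $\Delta=n$, and enlarging $C$, we obtain the following.

\begin{corollary}\label{cor:main}
For each $k\ge2$ and $\gamma>0$ there is $C$ such that every $n$-vertex graph with minimum degree at least $\big(\frac{k-1}{k}+\gamma\big)n$ contains every $k$-colourable $n$-vertex graph $H$ which
\begin{enumerate}[label={\rm(\alph*)}]
\item has maximum degree $\Delta$ and bandwidth at most $C^{-\Delta}n$, or
\item is $D$-degenerate and has bandwidth at most $C^{-D}n/\log^2n$. \qed
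\end{enumerate}
\end{corollary}

Part~(a) is Theorem~\ref{thm:BST} with the correct dependence of $\beta$ on $\Delta$. It applies to degrees up to a constant multiple of $\log n$, and covers, for example, spanning grids of dimension up to a constant multiple of $\sqrt{\log n}$. Part~(b) allows vertices of degree $\Omega(n/\log^2 n)$. To our knowledge it is the first spanning bandwidth theorem for degenerate graphs. We show in Section~\ref{sec:remarks} that the exponential factors are necessary, as is one factor $\log n$ in~(b). We do not know whether the second logarithm is needed. Theorem~\ref{thm:main} does not contain the result of~\cite{BTW}, which allows linear bandwidth for a narrower class of graphs, and we prove nothing here about sparse hosts.

\subsection{Outline of the paper}
The proof does not use the blow-up lemma. It uses the regularity lemma only with parameters depending on $k$ and $\gamma$. We embed $H$ by a random greedy procedure, which we steer with small random complete multipartite subgraphs of $G$.

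Several ingredients come from earlier work. Working in common neighbourhoods of random sets is dependent random choice~\cite{FSdrc}. The layering of $H$, and the recursive control of small candidate sets, adapt Lee's proof of the Burr--Erd\H{o}s conjecture~\cite{LeeBE}. We build the multipartite graphs by the induction of Nikiforov~\cite{Nik}, and we move from one clique to another as in~\cite[Section~5]{ABEST}. The final absorption switches single vertices, as in~\cite{BMPP}, and we construct the absorber by the multiplicative weights method~\cite{FrS}.

Section~\ref{sec:prelim} collects standard tools. We state three main lemmas in Section~\ref{sec:lemmas} and prove them in Section~\ref{sec:lemmaproofs}. The proof of Theorem~\ref{thm:main} is in Section~\ref{sec:proof}, and Section~\ref{sec:remarks} discusses optimality.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the logarithm to base two. For a set or tuple $S$ of vertices of $G$, we denote by $N(S)$ its \emph{common} neighbourhood in $G$, with $N(\emptyset)=V(G)$. In an acyclically oriented graph, if an edge is directed from $y$ to $x$ then $y$ is a \emph{parent} of $x$ and $x$ is a \emph{child} of $y$. The \emph{ancestors} of a set $S$ are the vertices from which a directed path, possibly of length zero, leads to $S$. We use Chernoff's inequality for binomial and hypergeometric variables~\cite[Chapter~2]{JLR} without further comment.

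\subsection{The regularity method}
Let $\cK$ be a non-empty family of $k$-tuples of vertices, each forming a clique. We call $\cK$ \emph{$\lambda$-branching} if, for each $0\le i<k$, every initial segment of length $i$ of a member of $\cK$ extends in at least $\lambda$ ways to an initial segment of length $i+1$ of a member of $\cK$.

\begin{lemma}\label{lem:tiles}
For $k\ge2$ and $\gamma>0$ there is $0<c\le\gamma$ with the following property. Let $F$ be a graph on $s\ge1/c$ vertices with $\delta(F)\ge\big(\frac{k-1}{k}+\frac\gamma4\big)s$. Then all but at most $\gamma s/40$ vertices of $F$ can be partitioned into \emph{tiles}, each consisting of $k$ parts of the same size, at least $cs$, such that the following holds. If $V_1,\dots,V_k$ are the parts of a tile, in any order, and $U_i\subseteq V_i$ satisfy $|U_i|\ge\gamma|V_i|/100$, then $U_1\times\dots\times U_k$ contains a $cs$-branching family.
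\end{lemma}
\begin{proof}
Apply the degree form of the regularity lemma (see~\cite{KS}) with density parameter much smaller than $\gamma$, regularity parameter much smaller still, and sufficiently many clusters. The reduced graph has relative minimum degree at least $\frac{k-1}{k}+\frac\gamma8$. By the Hajnal--Szemer\'edi theorem~\cite{HS}, disjoint copies of $K_k$ cover all but at most $k-1$ of its vertices. These copies are the tiles.

By the counting lemma, $U_1\times\dots\times U_k$ contains at least $c's^k$ cliques, where $c'=c'(k,\gamma)>0$. Take $c<c'/k$. While some initial segment has fewer than $cs$ extensions, delete all cliques that begin with it. This deletes at most $kcs^k$ cliques, so some remain.
\end{proof}

\subsection{Two averaging lemmas}

\begin{lemma}\label{lem:intersect}
Among any $s$ events of probability at least $c$ there are $\lceil cs/2\rceil$ whose intersection has probability at least $c2^{-s-1}$.
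\end{lemma}
\begin{proof}
With probability at least $c/2$, at least $cs/2$ of the events occur. There are at most $2^s$ ways to choose $\lceil cs/2\rceil$ of them.
\end{proof}

\begin{lemma}[Multiplicative weights]\label{lem:MW}
Let $P$ be a finite set and $g_1,\dots,g_M\colon P\to[0,1]$. Let $\pi_j$ be the probability measure on $P$ proportional to $\exp(-\sum_{i<j}g_i)$. If $\sum_j\Ex_{\pi_j}g_j\ge4\lambda$, then $\sum_jg_j\ge\lambda$ at all but at most $e^{-\lambda}|P|$ points of $P$.
\end{lemma}
\begin{proof}
Since $e^{-g}\le1-g/2$ on $[0,1]$, the average of $\exp(-\sum_jg_j)$ over $P$ is
\[\prod_j\Ex_{\pi_j}e^{-g_j}\le\prod_j\big(1-\tfrac12\Ex_{\pi_j}g_j\big)\le e^{-2\lambda}\,.\]
Now apply Markov's inequality.
\end{proof}

\section{Main lemmas}\label{sec:lemmas}

We first explain the idea. We orient $H$ so that each vertex has few parents, and embed parents before children. Each vertex $x$ of $H$ is assigned a short random sequence $T(x)$ of vertices of $G$, so that the sequences of adjacent vertices are completely joined. We embed $x$ in the common neighbourhood of the images of its parents and of the sequences of its neighbours. This candidate set always contains $T(x)$. A well-spread random sequence is very unlikely to lie in any given small set, so the candidate set is nearly always large. We choose the sequences for one region of $H$ at a time, which lets us direct each region to a part of $G$ of our choice. We use this freedom first to build an absorber, and then to fill the rest of $G$.

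We now fix the constants for Sections~\ref{sec:lemmas}--\ref{sec:proof}. We may assume $\gamma<1/k$. Let $c$ be given by Lemma~\ref{lem:tiles}, and put
\[h=\tbinom{k+1}{2},\qquad r=2h+4,\qquad q=\big\lceil(2/c)^{h+1}\big\rceil\,.\]
Let $K$ be a sufficiently large integer in terms of $k$, $\gamma$ and $c$. Given $D$ and $n$, put
\[d=4D,\quad t=432Kd,\quad\kappa=2^{Kt},\quad\alpha=\kappa^{-2K},\quad\theta=\alpha^{18K},\quad m=\lceil\alpha^8n\rceil\,.\]
Since $\log(1/\theta)=36K^3t$ is proportional to $D$, we can define $C=C(k,\gamma)$ by $C^D=\theta^{-40}$. We will use that
\begin{equation}\label{eq:const}
\alpha^{t/2}=\theta^{12d},
\end{equation}
and that, as $K$ is large, $1/\alpha$ exceeds each fixed polynomial in $K$ and $D$ that occurs below.

Let $G$ and $H$ be as in Theorem~\ref{thm:main}, and write $V=V(G)$. We may assume that $H$ has an edge, so its bandwidth $b$ satisfies
\begin{equation}\label{eq:b}
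1\le b\le\theta^{40}n/\log^2\Delta\,.
\end{equation}
In particular $n\ge\theta^{-40}$ is large and $Kt+d\le\log n$. Note also that any $k$ or fewer vertices of $G$ have at least $\gamma n\ge cn$ common neighbours.

Our first lemma prepares $H$. Given a proper $k$-colouring and an orientation of $H$, an \emph{end} is a vertex of colour $k$ with no children. The ends form an independent set, and all neighbours of an end are its parents.

\begin{lemma}[Lemma for $H$]\label{lem:H}
There are a proper colouring $\sigma\colon V(H)\to[k]$, an acyclic orientation of $H$ in which each vertex has at most $d$ parents, and a list of vertex sets consisting of the following, in this order:
\begin{itemize}
\item a set $S_0$ of $\lfloor\alpha^6n\rfloor$ ends;
\item $M_1$ \emph{large absorbing regions}, each consisting of the same number $s_1$ of ends;
\item $M_2\ge0$ \emph{small absorbing regions}, each consisting of one end;
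\item a set $I$ that contains all the preceding sets, with $|I|\le3\alpha^3n$;
\item some \emph{filling regions}, each of size at most $\theta n$.
\end{itemize}
With $\lambda_i=\alpha^2M_i/16$, they have the following properties.
\begin{enumerate}[label={\rm(H\arabic*)}]
\item\label{H1} All but at most $\theta^3n$ vertices lie in $I$ or in a filling region.
\item\label{H2} Each region is at distance more than $r$ from all ancestors of all earlier sets in the list.
\item\label{H3} We have $\lambda_1s_1\ge\alpha^6n$. Moreover, either $M_2=0$ and $ne^{-\lambda_1}<1$, or $ne^{-\lambda_1}\le\lambda_2$ and $n^2e^{-\lambda_2}<1$.
\end{enumerate}
\end{lemma}

The sets $S_0$ and $I$ do not count as regions. Our second lemma reserves some \emph{pools} in $G$. The pool $R_a$ will be available to vertices whose candidate set has size roughly $\theta^an$. Put $a^*=\lfloor\log n/(4\log\theta^{-1})\rfloor$.

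\begin{lemma}[Lemma for $G$]\label{lem:G}
There are disjoint sets $R_1,\dots,R_{a^*}\subseteq V$, whose union $R$ has size at most $3\theta n$, such that the following holds for each $a\le a^*$. If $S\subseteq V$ satisfies $|S|\le Kt+d$ and $|N(S)|\ge\theta^an$, then $|N(S)\cap R_a|\ge\theta^{2a}n/2$.
\end{lemma}

The third lemma supplies the sequences $T(x)$. A \emph{column} is a sequence of vertices of $G$, with repetitions allowed. Two columns are \emph{joined} if every entry of one is adjacent to every entry of the other. A \emph{frame} is a $k$-tuple of pairwise joined columns of the same length. Its $i$th column has \emph{colour} $i$, and its \emph{rows} are defined in the obvious way. A \emph{request} is one of the following:
\begin{enumerate}
\item[(A)] a probability measure $\nu$ on $V^2$;
\item[(F)] a set $W\subseteq V$ with $|W|\ge m$, together with a $c|W|$-branching family $\cK\subseteq W^k$.
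\end{enumerate}

\begin{lemma}[Guide lemma]\label{lem:guide}
There is a random frame $Z$ with $qt$ rows, called the \emph{base}, which takes each value with probability at most $\alpha^{-t/8}n^{-kqt}$.

For each value of $Z$ and each request there is a random \emph{guide}. It consists of a set $J$ of $t$ rows of $Z$, of $h$ \emph{new} columns of length $t$, each with a colour, and, for a request of type~{\rm(A)}, of pairs $\omega_1,\dots,\omega_t\in V^2$. It has the following properties.
\begin{enumerate}[label={\rm(G\arabic*)}]
\item\label{G1} The new columns and the columns of $Z$ restricted to $J$ are arranged, according to a fixed pattern, into frames $Z_0,\dots,Z_h$. Consecutive frames share $k-1$ columns, all columns of $Z_0$ are new, and $Z_h$ is the restriction of $Z$ to $J$.
\item\label{G2} For type~{\rm(A)}, both vertices of each $\omega_i$ are adjacent to all entries of the first $k-1$ columns of $Z_0$. The guide takes each value with probability at most $\alpha^{-t/8}n^{-ht}\prod_i\nu(\omega_i)$.
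\item\label{G3} For type~{\rm(F)}, each row of $Z_0$ is in $\cK$. The guide takes each value with probability at most $\theta^{-t/4}n^{-ht}$.
\end{enumerate}
\end{lemma}

\section{Proofs of the main lemmas}\label{sec:lemmaproofs}

\begin{proof}[Proof of Lemma~\ref{lem:H}]
Let $L_0=V(H)$, and let $L_{i+1}$ be the set of vertices of degree more than $d$ in $H[L_i]$. As $H[L_i]$ has at most $D|L_i|$ edges, $|L_{i+1}|\le|L_i|/2$. Take a proper $k$-colouring, with the colours named so that at least $n/(2k)$ vertices of $L_0\setminus L_1$ have colour $k$. Direct each edge between two different layers $L_i\setminus L_{i+1}$ away from the layer with the larger index. Direct each edge inside a layer from the smaller colour to the larger. This orientation is acyclic, each vertex has at most $d$ parents, and there are at least $n/(2k)$ ends.

Let $i_0=\lceil\log(\Delta^{r+1}\theta^{-4})\rceil$, $L=L_{i_0}$ and $\ell=ki_0$. Let $L^+$ be the set of vertices within distance $r$ of $L$. Then $|L^+|\le\Delta^{r+1}2^{-i_0}n\le\theta^4n$. Each ancestor of a vertex $x$ either lies in $L$ or is joined to $x$ by a directed path of length at most $\ell$. So $x$ has at most $d^{\ell+1}$ ancestors outside $L$. Put $\Theta=d^{\ell+1}\Delta^{r+1}/\theta$. Both $\ell+r$ and $\log\Theta$ are at most $\log\Delta$ times a fixed polynomial in $K$ and $D$, and hence
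\begin{equation}\label{eq:ell}
\ell+r,\ \log\Theta\ \le\ \alpha^{-1}\log\Delta\,.
\end{equation}

Let $w=\lfloor\theta n/\log\Delta\rfloor$. Cut a numbering of bandwidth $b$ into \emph{intervals} of $w$ vertices, separated by \emph{gaps} of $(\ell+r)b$ vertices; the last piece may be shorter. Distinct intervals are at distance more than $\ell+r$ in $H$. By~\eqref{eq:b} and~\eqref{eq:ell} we have $(\ell+r)b\le\theta^4w$, so the gaps contain at most $\theta^4n$ vertices.

Call an interval \emph{rich} if it contains at least $w/(6k)$ ends outside $L^+$. The rich intervals contain at least $n/(4k)$ ends in total, so there are at least $n/(4kw)$ of them. Let $M_1=\lfloor\alpha^3n/w\rfloor$. Choose three disjoint groups of $M_1$ rich intervals, and let $I$ be their union. Each group contains at least $\alpha^3n/(12k)$ ends outside $L^+$.

Take $S_0$ from the first group. From each interval of the second group take $s_1=\lceil w/(6k)\rceil$ ends outside $L^+$, forming a large absorbing region. If $\Theta>\sqrt n$, let $M_2=0$. Otherwise let $M_2=\lfloor n/\Theta\rfloor$, and choose $M_2$ ends outside $L^+$ from the third group, one by one, each at distance more than $r$ from all ancestors of the earlier ones. This is possible because at most $M_2d^{\ell+1}\Delta^{r+1}\le\theta n$ vertices outside $L^+$ are ever excluded. The filling regions are the non-empty sets obtained from the remaining intervals by deleting $L^+$.

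Property~\ref{H1} is clear. Property~\ref{H2} holds because all regions avoid $L^+$, and ancestors outside $L$ of a subset of an interval are within distance $\ell$ of that interval. For~\ref{H3}, we have $\lambda_1s_1\ge\alpha^5n/(192k)\ge\alpha^6n$ and, by~\eqref{eq:ell},
\[\lambda_1\ge\frac{\alpha^5\log\Delta}{32\theta}\ge5\log\Theta\,.\]
Thus $ne^{-\lambda_1}\le n\Theta^{-5}$, which is less than $1$ if $\Theta>\sqrt n$. Otherwise $\lambda_2\ge\alpha^2n/(32\Theta)$, and this exceeds both $n\Theta^{-5}$ and $2\log n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
Independently for each vertex, put it in $R_a$ with probability $\theta^a$ for each $a\le a^*$, and in no pool otherwise. Since $\theta^{2a^*}n\ge\sqrt n$, a given pair $(S,a)$ fails with probability at most $e^{-\sqrt n/8}$. There are $n^{O(\log n)}$ such pairs, and $|R|\le3\theta n$ with high probability.
\end{proof}

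\begin{proof}[Proof of Lemma~\ref{lem:guide}]
We grow an array column by column, discarding rows as we go. Suppose that $s\le q^2t$ rows remain. Let $(\Omega,\mu)$ be a finite probability space in which each row has a set of \emph{admissible} elements of measure at least $c$. To \emph{add a column}, use Lemma~\ref{lem:intersect} to keep $\lceil cs/2\rceil$ rows whose admissible sets have an intersection $\Omega'$ of measure at least $c2^{-s-1}\ge1/\kappa$. Give each of these rows a new entry, drawn independently from $\mu$ conditioned on $\Omega'$. This has two consequences.
\begin{enumerate}[label=(\roman*)]
\item Each new entry is admissible for \emph{every} remaining row.
\item Given all earlier choices, a new entry takes any value $\omega$ with probability at most $\kappa\mu(\omega)$.
\end{enumerate}
Unless we say otherwise, $\mu$ is the uniform measure on $V$.

For the base, start with $q^2t$ empty rows and add $k$ columns. A vertex is admissible for a row if it is adjacent to all entries of that row. At least $qt$ rows remain, and we keep exactly $qt$. By~(i) they form a frame $Z$. Summing over the possible sets of surviving rows and using~(ii), each value of $Z$ has probability at most $2^{q^2t}(\kappa/n)^{kqt}\le\alpha^{-t/8}n^{-kqt}$.

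For a guide, start with the $qt$ rows of $Z$. We first add $k$ \emph{target} columns, which will form $Z_0$.

For type~(A), we begin by adding a column of pairs from $(V^2,\nu)$, all pairs being admissible. We then add the target columns. A vertex is admissible if it is adjacent to the earlier target entries of the row and, in the first $k-1$ columns, to both vertices of the pair in that row. These are at most $k$ adjacency conditions, so the admissible set has measure at least $c$.

For type~(F), let $\mu$ be uniform on $W$. A vertex is admissible if it extends the target entries of the row to an initial segment of a member of $\cK$. In both cases the target columns form a frame, by~(i).

We now transform the base frame into the target frame. For $j=1,\dots,k$ in turn, do the following. For $i=j+1,\dots,k$, replace the current column of colour $i$ by a newly added column. Here a vertex is admissible for a row if it is adjacent to the entries of that row in the other $k-1$ current columns and in the $j$th target column. These are again at most $k$ conditions. After this, replace the current column of colour $j$ by the $j$th target column. It is joined to the columns of larger colour by construction, and to those of smaller colour because they are target columns.

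This gives $h$ replacements, and so frames $Z_h,\dots,Z_0$, using $k+\binom k2=h$ new columns. We added at most $h+1$ columns, so at least $t$ rows remain. Let $J$ consist of $t$ of them. Now~\ref{G1} and the first statements of~\ref{G2} and~\ref{G3} hold. By~(ii), a given guide has probability at most $\kappa^{(h+1)t}n^{-ht}\prod_i\nu(\omega_i)$ for type~(A), and at most $(\kappa/m)^{ht}\le\alpha^{-9ht}n^{-ht}$ for type~(F). The stated bounds follow because $K$ is large.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We apply Lemmas~\ref{lem:H} and~\ref{lem:G}, and describe a random procedure which builds a partial embedding $\phi$ of $H$ in $G$. We then show that with positive probability it can be completed.

The procedure starts by sampling the base $Z$. It then runs one \emph{stage} for each set in the list of Lemma~\ref{lem:H}, and a last stage for $V(H)$. In the stage for a set $S$ we first, if $S$ is a region, make a request and sample a guide for $S$. We then \emph{treat} all untreated ancestors of $S$, parents before children, in an order fixed in advance. To treat a vertex is to embed it or, for vertices of $S_0$ only, to \emph{set it aside}. Let $B\subseteq S_0$ be the set of vertices set aside. By~\ref{H2}, the vertices of a region are treated in the stage for that region.

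\subsection*{Candidate sets}
Let $x\in V(H)$. If $x$ is at distance $i\le h+1$ from a region, let $T(x)$ be the column of colour $\sigma(x)$ in the frame $Z_{\max(i-1,0)}$ of the guide for that region. Otherwise let $T(x)$ be the column of colour $\sigma(x)$ in $Z$. By~\ref{H2} this is unambiguous, and by~\ref{G1} adjacent vertices receive joined columns.

Let $\Gamma(x)$ be the set of all entries of the columns $T(y)$ with $y\in N_H(x)$. If $x$ has a neighbour in an absorbing region, we also put into $\Gamma(x)$ the vertices of the pairs $\omega_1,\dots,\omega_t$ of its guide. Such an $x$ has colour less than $k$, so by~\ref{G2} we always have $T(x)\subseteq N(\Gamma(x))$. Also $|\Gamma(x)|\le Kt$.

A region \emph{governs} the vertices within distance $h+2$ of it. Each $x$ is governed by at most one region, and $T(x)$ and $\Gamma(x)$ are determined by $Z$ and the guide for that region, if there is one. By~\ref{H2}, they are determined before $x$ or any parent of $x$ is treated.

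When we come to treat $x$, let $Q(x)$ be the tuple of images of its parents. The \emph{candidate set} of $x$ is
\[A(x)=N\big(\Gamma(x)\cup Q(x)\big)\,.\]
Every vertex $y$ with a child will be embedded in $A(y)\subseteq N(\Gamma(y))$. It follows that
\begin{equation}\label{eq:key}
T(x)\subseteq A(x)\,,
\end{equation}
and that for $x$ in an absorbing region all pairs of its guide lie in $N(Q(x))^2$. The \emph{level} $a(x)$ is the least integer $a\ge1$ with $|A(x)|\ge\theta^an$.

\subsection*{Requests for absorbing regions}
Let $P=B\times V$. An embedded end $x$ \emph{serves} the pair $(x',v)\in P$ if
\[v\in N(Q(x))\quad\text{and}\quad\phi(x)\in A(x')\,.\]
In this case we could move $x$ to $v$ and give its old place to $x'$.

The large absorbing regions form one \emph{run}, and the small ones form another. After the stage for the $j$th region of a run, let $g_j(x',v)$ be the proportion of its vertices that serve $(x',v)$. Define $\pi_j$ from $g_1,\dots,g_{j-1}$ as in Lemma~\ref{lem:MW}. For the $j$th region we make a request of type~(A), where $\nu$ is the law of the pair $(v,u)$ obtained by drawing $(x',v)$ from $\pi_j$ and then $u$ uniformly from $A(x')$.

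\subsection*{Requests for filling regions}
At the end of the stage for $I$, let $V'$ be the set of unused vertices outside $R$. By the rules below, only vertices of $I\setminus B$ have been embedded outside $R$, so
\begin{equation}\label{eq:Vprime}
|V'|\ge n-|R|-|I|+|B|\ge(1-\gamma/4)n\,.
\end{equation}
Each vertex is therefore non-adjacent to at most $(\frac1k-\frac34\gamma)|V'|$ vertices of $V'$. A random equitable partition shows that $V'$ can be split into \emph{chunks}, of sizes between $m$ and $2m$, so that each vertex is non-adjacent to at most a $(\frac1k-\frac\gamma2)$-fraction of each chunk.

We use the chunks in turn. Let $W$ be the current chunk together with a \emph{remainder} of at most $\gamma m/4$ unused vertices from earlier chunks, initially empty. Then $m\le|W|\le3m$ and $\delta(G[W])\ge(\frac{k-1}{k}+\frac\gamma4)|W|$. We apply Lemma~\ref{lem:tiles} to $G[W]$ and work through the tiles one at a time. Initially all vertices of $W$ are \emph{free}.

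At the start of the stage for a filling region $S$, order the parts $V_1,\dots,V_k$ of the current tile so that colours which occur more often in $S$ correspond to parts with at least as many free vertices. Let $U_i$ be the set of free vertices in $V_i$. We make the request of type~(F) given by $W$ and a $c|W|$-branching family in $U_1\times\dots\times U_k$. At the end of the stage we declare exactly $|S\cap\sigma^{-1}(i)|$ vertices of $U_i$ to be no longer free, including all those that were used. By the choice of ordering, the numbers of free vertices in the $k$ parts never differ by more than $\theta n$.

We leave a tile as soon as some part $V_i$ has fewer than $\gamma|V_i|/100$ free vertices. Since $\theta n\le\gamma cm/100$, there is room for each region up to that point, and afterwards at most a $\gamma/50$-fraction of the tile is free. When no tiles are left, at most $(\frac{\gamma}{50}+\frac{\gamma}{40})3m\le\gamma m/4$ vertices of $W$ are free. They form the next remainder.

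\subsection*{Embedding rules}
Most vertices $x$ are given a \emph{test}, and if they pass it they are treated by one of the first three rules.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} Suppose $x\in I$ is not in an absorbing region. It passes if $|A(x)|\ge\alpha n$. We then set it aside if $x\in S_0$. Otherwise we embed it to a uniformly random unused vertex of $A(x)\setminus R$.
\item\label{E2} Suppose $x$ is in the $j$th region of a run, with request $\nu$. It passes if $\nu\big(N(Q(x))^2\big)\ge\alpha$. We then embed it to an unused vertex of $N(Q(x))\setminus R$, chosen so that the pairs served by $x$ have $\pi_j$-measure at least $\alpha^2/2$.
\item\label{E3} Suppose $x$ is in a filling region. It passes if $|A(x)\cap U_{\sigma(x)}|\ge2\theta n$. We then embed it to a uniformly random unused vertex of $A(x)\cap U_{\sigma(x)}$.
\item\label{E4} If $x$ has no test, or fails its test, we embed it to a uniformly random unused vertex of $A(x)\cap R_a$, where $a=a(x)$.
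\end{enumerate}
The procedure \emph{aborts} if in~\ref{E4} we have $a>a^*$, or at least $\theta^{2a}n/4$ vertices of $R_a$ are already used. It also aborts if $|B|<|S_0|/2$ at the end of the first stage.

\begin{claim}\label{cl:defined}
Until it aborts, the procedure can be carried out. Each vertex $y$ with a child is embedded uniformly at random in a subset of $A(y)$ of size at least $\theta^{3a(y)}n$.
\end{claim}
\begin{proof}
In~\ref{E1} there are at least $\alpha n-|R|-|I|\ge\theta n$ choices. In~\ref{E3} there are at least $2\theta n-\theta n$. In~\ref{E4} there are at least $\theta^{2a}n/4$, by Lemma~\ref{lem:G}. Rule~\ref{E2} applies only to ends. This proves the second statement.

In~\ref{E2}, at most $|R|+|I|\le\alpha^2n/2$ vertices are used or in $R$; call the others \emph{allowed}. Each $x'\in B$ has $|A(x')|\ge\alpha n$. So a pair $(v,u)$ drawn from $\nu$ has $u$ not allowed with probability at most $\alpha/2$. Since $x$ passed its test,
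\[\frac\alpha2\le\frac1{\alpha n}\sum_{u}\pi_j\big\{(x',v):v\in N(Q(x)),\ u\in A(x')\big\}\,,\]
where $u$ runs over the allowed vertices of $N(Q(x))$. Some term is at least $\alpha^2/2$, as required.

Finally, we do not run out of chunks. Otherwise, by~\eqref{eq:Vprime} and $|B|\ge\alpha^6n/4>|R|+m$, the filling regions treated so far would have at least $|V'|-\gamma m/4>n-|I|$ vertices. This is impossible, as they are disjoint from each other and from $I$.
\end{proof}

\subsection*{Analysis of the procedure}
Fix a vertex $x$ with $f\le d$ parents. For $Q\in V^f$ put $A_Q=N(\Gamma(x)\cup Q)$. For each integer $a\ge1$, let
\[\cB_a(x)=\big\{Q\in V^f:T(x)\subseteq A_Q\text{ and }|A_Q|<\theta^an\big\}\,.\]
If $x$ has a test, let $\cB(x)$ be the set of $Q\in V^f$ such that
\begin{itemize}
\item in case~\ref{E1}, $T(x)\subseteq A_Q$ and $|A_Q|<\alpha n$;
\item in case~\ref{E2}, $\omega_1,\dots,\omega_t\in N(Q)^2$ and $\nu\big(N(Q)^2\big)<\alpha$;
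\item in case~\ref{E3}, $T(x)\subseteq A_Q\cap U_{\sigma(x)}$ and $|A_Q\cap U_{\sigma(x)}|<2\theta n$.
\end{itemize}
If the procedure aborts before the relevant guide is sampled, these sets are empty. They are determined before any parent of $x$ is treated. By~\eqref{eq:key}, the remark following it, and~\ref{G3}, we have $Q(x)\in\cB_a(x)$ whenever $a(x)>a$, and $Q(x)\in\cB(x)$ whenever $x$ fails its test.

\begin{claim}\label{cl:few}
We have $\Ex|\cB_a(x)|\le\theta^{(a-1/2)t}n^f$ and $\Ex|\cB(x)|\le\alpha^{t/2}n^f$.
\end{claim}
\begin{proof}
Fix $Q$. The point is that $\Gamma(x)$ involves no column of colour $\sigma(x)$, so $A_Q$ does not depend on the entries of $T(x)$ once the other data are given.

Suppose first that $x$ is within distance $1$ of a region, so that $T(x)$ is a new column. Condition on the history up to the request for that region. This fixes $Z$, and also $\nu$ or the sets $U_i$. We sum the bound in~\ref{G2} or~\ref{G3} over the at most $2^{qt}\le\alpha^{-t/8}$ sets $J$, over the pairs and the other new columns, and last over $T(x)$. Requiring $T(x)$ to lie in a given set of size less than $\eta n$, where $\eta\le1$, contributes a factor of at most $\eta^t$. In the same way, requiring all pairs to lie in a given set of $\nu$-measure less than $\eta$ contributes at most $\eta^t$. So each of the events defining our sets has probability at most $\Lambda\eta^t$ for the appropriate $\eta$, where $\Lambda=\alpha^{-t/4}$ for an absorbing region and $\Lambda=\alpha^{-t/8}\theta^{-t/4}$ for a filling region.

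For any other $x$, the sets $\Gamma(x)$ and $T(x)$ depend only on $Z$ and, if $x$ is governed by a region, on $J$ and the new columns of its guide. The bounds in~\ref{G2}, summed over the pairs, and in~\ref{G3} hold whatever the history. We may therefore multiply them by the bound for $Z$ and sum as before, now also over $Z$. This costs a further factor $\alpha^{-t/8}$. If $x$ is not governed by any region, we use only the bound for $Z$.

In all cases $\Lambda\le\theta^{-t/2}$, and $\Lambda\le\alpha^{-t/2}$ unless $x$ is governed by a filling region. By~\ref{H2}, no vertex of $I$ is governed by a filling region. Taking $\eta=\theta^a$ gives the first bound. Taking $\eta=\alpha$ in cases~\ref{E1} and~\ref{E2}, and $\eta=2\theta$ in case~\ref{E3}, gives the second, since $(4\theta)^{t/2}\le\alpha^{t/2}$.
\end{proof}

In the next claim, any event concerning a vertex includes the condition that the procedure reaches that vertex.

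\begin{claim}\label{cl:levels}
For each vertex $x$ and each integer $a\ge1$ we have $\Pr[a(x)>a]\le\theta^{5a}$. Each vertex fails its test with probability at most $\theta^5$.
\end{claim}
\begin{proof}
Let $\cB\subseteq V^f$ be determined before any parent of $x$ is treated. The level of a parent $y$ is known just before $y$ is embedded. By Claim~\ref{cl:defined}, the conditional probability that $a(y)\le2a$ and $y$ is embedded to a given vertex is at most $\theta^{-6a}/n$. Multiplying over the parents in order and summing over the tuples in $\cB$, we obtain
\begin{equation}\label{eq:rec}
\Pr\big[Q(x)\in\cB\big]\le\sum_{y\text{ parent of }x}\Pr\big[a(y)>2a\big]+\theta^{-6ad}\,\frac{\Ex|\cB|}{n^f}\,.
\end{equation}
We prove the first statement for all $a$ at once, by induction along the order of treatment. By~\eqref{eq:rec} with $\cB=\cB_a(x)$, and Claim~\ref{cl:few},
\[\Pr[a(x)>a]\le d\theta^{10a}+\theta^{a(t/2-6d)}\le\theta^{5a}\,.\]
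Now use~\eqref{eq:rec} with $a=1$ and $\cB=\cB(x)$. By Claim~\ref{cl:few} and~\eqref{eq:const}, $x$ fails its test with probability at most $d\theta^{10}+\theta^{-6d}\theta^{12d}\le\theta^5$.
\end{proof}

\begin{claim}\label{cl:success}
With positive probability the procedure does not abort, and in each run at least half of the vertices pass their tests.
\end{claim}
\begin{proof}
We use Claim~\ref{cl:levels} and Markov's inequality. Since $\theta^{a^*}\le n^{-1/4}/\theta$, some vertex has level more than $a^*$ with probability at most $n\theta^{5a^*}\le n^{-1/4}\theta^{-5}\le\theta$.

By~\ref{H1}, the expected number of vertices treated by~\ref{E4} is at most $\theta^3n+\theta^5n$. So $\theta^2n/4$ vertices of $R_1$ are used with probability at most $8\theta$. For $a\ge2$, the expected number of vertices of level $a$ is at most $\theta^{5a-5}n$. So $\theta^{2a}n/4$ vertices of $R_a$ are used with probability at most $4\theta^{3a-5}$.

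Finally, for $S_0$ and for each of the two runs, more than half of the vertices fail with probability at most $2\theta^5$. All these probabilities sum to less than $1$.
\end{proof}

\subsection*{Completing the embedding}
Fix an outcome as in Claim~\ref{cl:success}. Then $\phi$ is an embedding of $H-B$, and the set $Y$ of unused vertices of $G$ has size $|B|$.

By~\ref{E2}, in the run of $M_i$ regions we have $\sum_j\Ex_{\pi_j}g_j\ge\alpha^2M_i/4=4\lambda_i$. Call a pair in $P$ \emph{poor} if fewer than $|B|$ vertices of large absorbing regions serve it. Since $\lambda_1s_1\ge|B|$, Lemma~\ref{lem:MW} shows that at most $e^{-\lambda_1}|B|n$ pairs are poor. By averaging, there is a bijection $\psi\colon B\to Y$ such that at most $ne^{-\lambda_1}$ of the pairs $(x',\psi(x'))$ are poor.

By~\ref{H3}, if $M_2=0$ then none of these pairs is poor. Otherwise at most $\lambda_2$ of them are, and Lemma~\ref{lem:MW} shows that every pair in $P$ is served by at least $\lambda_2$ vertices of small absorbing regions. In either case we can greedily choose distinct ends, one for each $x'\in B$, such that the end $x$ chosen for $x'$ serves $(x',\psi(x'))$.

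For each such pair of vertices, embed $x'$ to $\phi(x)$ and move $x$ to $\psi(x')$. All the vertices involved are ends, so none of their neighbours moves. By the definition of serving, the resulting bijection from $V(H)$ to $V$ maps edges to edges. This proves Theorem~\ref{thm:main}. \qed

\section{Concluding remarks}\label{sec:remarks}

\subsection{Optimality of Theorem~\ref{thm:main}}
Fix a small $\eps>0$. Both of the following examples have $H$ bipartite and $\delta(G)\ge(1-2\eps)n$, so they apply to every $k$ and every $\gamma<1/k$.

The exponential factor is necessary, by a construction in the manner of Graham, R\"odl and Ruci\'nski~\cite{GRR}. Let $\Delta$ be large, let $n_0=\lfloor e^{\eps^2\Delta/200}\rfloor$, and let $s=\lceil100\eps^{-1}\ln n_0\rceil$. By Chernoff's inequality and a union bound, a typical $G_0=G(n_0,1-\eps)$ has minimum degree at least $(1-2\eps)n_0$, and for any two $s$-sets $X,X'$ at least $\eps s^2/2$ pairs in $X\times X'$ are non-adjacent. Let $n$ be any multiple of $n_0$, and let $G$ be the balanced blow-up of $G_0$ on $n$ vertices. Put $b=sn/n_0$. Let $H$ consist of $\Delta$ independent random perfect matchings between two $b$-sets $Y$ and $Y'$, together with isolated vertices. Its bandwidth is less than $2b=2^{-\Omega(\Delta)}n$.

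A copy of $H$ in $G$ gives a homomorphism from $H[Y\cup Y']$ to $G_0$ with fibres of size at most $b/s$. Fix any map with such fibres. It sends the uniform measures on $Y$ and $Y'$ to convex combinations of uniform measures on $s$-sets. So it sends at least $\eps b^2/2$ pairs of $Y\times Y'$ to non-adjacent pairs, and at least $\eps b/4$ vertices of $Y$ each lie in at least $\eps b/4$ such pairs. Exposing the partners of $\lceil\eps b/8\rceil$ of these vertices, we see that one random matching avoids all such pairs with probability at most $(1-\eps/8)^{\eps b/8}\le e^{-\eps^2b/64}$. As $n_0^{2b}e^{-\Delta\eps^2b/64}<1$, some choice of $H$ is not contained in $G$. Since $H$ is $\Delta$-degenerate, the factor $C^D$ in Theorem~\ref{thm:main} is also necessary.

One logarithmic factor is necessary even for forests, by the example which shows that the tree embedding theorem of Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSStrees} is sharp. A typical $G(n,1-\eps)$ has no dominating set of size $s=\lfloor\log n/(2\log\eps^{-1})\rfloor$. So it contains no spanning forest of $s$ stars of nearly equal size, although this forest has bandwidth $O(n/\log n)$.

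\subsection{Open questions}
Can $\log^2\Delta$ in Theorem~\ref{thm:main} be replaced by $\log\Delta$? In our proof one logarithm counts the large absorbing regions. The other is the distance between them, which lets us finish one region before choosing the guide for the next.

It would also be interesting to extend the results of~\cite{ABET,ABEST} to unbounded degrees. Claims~\ref{cl:few} and~\ref{cl:levels} use only that the guides are well spread. Our proof of Lemma~\ref{lem:guide}, however, needs admissible sets of constant measure, so a subgraph of a sparse random graph would require a different construction.

\end{document}
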